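\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\genus}{genus}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\tr}{tr}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Proposition}[equation]{Proposition}
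\newtheorem{Claim}[equation]{Claim}
\newtheorem*{MOC}{Multiplicity One Conjecture}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\numberwithin{equation}{section}

\title[A local multiplicity one theorem]{A local multiplicity one theorem for mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Multiplicity One Conjecture for embedded mean curvature flows of surfaces in arbitrary open subsets of $\IR^3$, assuming only that the genus stays bounded near the point in question. The result holds through singularities and for all blow-up limits. It contains the theorem of Bamler--Kleiner on compact flows. For smooth flows we show that the genus bound is also necessary for the tangent flows to be smooth with multiplicity one, and that the set where it fails has no compact component. Our estimate is explicit in the genus. It yields a compactness theorem under weak convergence of the initial data, and an almost regular flow starting from any properly embedded surface of finite genus. In every dimension, we show that all blow-up limits have multiplicity one and a singular set of codimension three if and only if the negative part of the scalar curvature has a small scale-invariant weak-$L^1$ tail.
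\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background and overview}
A family of hypersurfaces $\MM_t$ in an open subset of $\IR^{n+1}$ is a mean curvature flow if its normal velocity satisfies
\[ \partial_t \mathbf{x} = \bH . \]
Its singularities are studied by rescaling. By Huisken's monotonicity formula \cite{Hui}, rescalings subconverge to flows in the sense of Brakke \cite{Bra}, and the limits at a fixed point, called tangent flows, are self-similar. The convergence is only that of measures, so several sheets may merge in the limit. For embedded surfaces in $\IR^3$, Ilmanen \cite{Ilm95} used bounds on the area ratios and the genus to show that tangent flows have smooth support. He conjectured that no merging occurs.

\begin{MOC}
The tangent flows of an embedded mean curvature flow of surfaces in $\IR^3$ have multiplicity one.
\end{MOC}

White \cite{Whi00} established multiplicity one for mean convex flows, and Li--Wang \cite{LW} for surfaces with a type-I bound on $\bH$. Bamler--Kleiner \cite[Theorem~1.2]{BK} proved the conjecture for \emph{compact} surfaces. Their theorem covers all blow-up limits and applies to a class of singular flows which they call almost regular. Sun--Wang--Xue \cite{SWX} recently gave a second proof for tangent flows of closed surfaces at the first singular time. See also \cite[Appendix~A]{Yau89} for flows of spheres in a Riemannian $3$-sphere. For $n \geq 3$, Han--Wang \cite{HW} treated tangent flows of closed hypersurfaces at the first singular time, assuming that $\int_{\MM_t}|A|^n$ stays bounded.

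The proofs in \cite{BK,SWX} are global. The first integrates the logarithm of a separation function over the entire surface. The second uses the energy of a harmonic extension to all of $\IR^3$. The conjecture itself, however, concerns a single point. This suggests the following question.
\begin{quote}\it
Which information about a flow near a point forces its blow-up limits there to have multiplicity one and to be regular?
\end{quote}

We answer this question by giving conditions that are necessary and sufficient. For smooth flows of surfaces the condition is a local bound on the genus. In general dimension it is a weak integral lower bound on the scalar curvature. The proof is a pointwise comparison argument and does not use the main theorems of \cite{BK,SWX}.

\subsection{Statement of the main results}\label{subsec_results}
By a \emph{flow} we mean an $n$-dimensional integral Brakke flow $(\mu_t)_{t\in I}$, $n \geq 2$, in an open set $U\subset\IR^{n+1}$ over an interval $I=(a,T)$. We denote the flow and its support by $\MM$. Nothing is assumed near $\partial U$ or as $t\nearrow T$.

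A point of $\MM$ is \emph{regular} if near it the flow is smooth, embedded and of multiplicity one. All other points are \emph{singular}. Dimensions of subsets of spacetime refer to the parabolic metric, so a smooth flow has dimension $n+2$.

\begin{Definition}
A flow is \textbf{nearly smooth} if it is unit-regular and its singular set in $U\times I$ has zero $n$-dimensional parabolic Hausdorff measure.
\end{Definition}

Smooth, properly embedded flows are nearly smooth, whatever happens at time $T$. So are the almost regular flows of \cite{BK}, compact or not (Lemma~\ref{Lem_ar}). If $n=2$, then almost every time-slice of a nearly smooth flow is a smooth surface.

A \emph{blow-up limit at} $X_*=(x_*,t_*)$, where $x_*\in U$, $a<t_*\leq T$ and $t_*<\infty$, is a Brakke limit of parabolic rescalings $r_i^{-1}(\MM-X_i)$ with $r_i\to0$, $X_i=(x_i,t_i)\to X_*$ and $t_i\leq T$.

\begin{Theorem}\label{Thm_main}
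Let $\MM$ be a nearly smooth flow of surfaces in an open subset of $\IR^3$. Suppose that $X_*$ has a neighborhood $U'\times I'$ such that $\genus(\MM_t\cap U')\leq g$ for almost all $t\in I\cap I'$. Then every blow-up limit at $X_*$ is an almost regular flow of genus $\leq g$ whose singular set has dimension $\leq1$.

In particular, every blow-up limit has multiplicity one, and every non-empty tangent flow is a smooth, embedded shrinker of multiplicity one for $t<0$.
\end{Theorem}

This removes the compactness assumption from \cite[Theorem~1.2]{BK} and weakens its integrability assumption on the local scale. The theorem applies to non-compact surfaces of finite genus, with no bound on curvature or entropy. It also applies at interior points of flows of a fixed compact surface with boundary, regardless of the boundary condition.

The next theorem makes no topological assumption. It shows that for smooth flows the hypothesis of Theorem~\ref{Thm_main} cannot be weakened, and that a failure must extend to $\partial U$ or to infinity.

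\begin{Theorem}\label{Thm_Z}
Let $\MM$ be a smooth, properly embedded flow of surfaces in $U\times(a,T)$, where $U\subset\IR^3$ and $T<\infty$. Let $Z$ be the closure in $U$ of the set of $x$ for which some non-empty tangent flow at $(x,T)$ is not a smooth, embedded shrinker of multiplicity one. Then:
\begin{enumerate}[label=(\alph*)]
\item $x\notin Z$ if and only if the genus of $\MM_t$ in some neighborhood of $x$ stays bounded as $t\nearrow T$.
\item $Z$ has no compact connected component. In particular, it has no isolated points.
\end{enumerate}
\end{Theorem}

Both theorems rest on the following estimate. It involves a local scale function $\rr$ (Definition~\ref{Def_r}), which is roughly the largest radius at which the flow is a single, almost flat sheet. We say that a flow has \emph{area ratios $\leq\la$} if $\mu_t(B(x,r))\leq\la r^n$ whenever $B(x,r)\subset U$ and $t\in I$.

\begin{Theorem}\label{Thm_key}
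Let $\MM$ be a nearly smooth flow of surfaces with area ratios $\leq\la$ and with $\genus(\MM_t)\leq g$ for almost all $t$. Suppose that $B(x_0,80)\subset U$, $t_0-1\in I$ and $t_0\leq T$. If $0<\sigma\leq1$ and
\[ \mu_{t_0-1}\big(\{\rr<\sigma\}\cap B(x_0,16)\big)\leq\tfrac18, \]
then for all $0<r\leq\frac1{576}$
\[ \mu_{t_0-r^2}\big(\{\rr<\kappa\sigma r\}\cap B(x_0,16r)\big)\leq\tfrac18r^2,\qquad \kappa=\exp\big({-e^{C(\la)(1+g)}}\big). \]
\end{Theorem}

Only a bound in measure is needed at the initial time. This allows us to replace the smooth convergence of compact initial surfaces in \cite[Theorem~1.7]{BK} by weak local convergence.

\begin{Theorem}\label{Thm_cpt}
Let $(\mu^i_t)_{t\in[0,T)}$ be Brakke flows of surfaces in $\IR^3$ that are nearly smooth for $t>0$ and have genus $\leq g$ at almost all times. Suppose that the area ratios of $\mu_0^i$ are bounded on each bounded set, uniformly in $i$, and that $\mu^i_0\to\HH^2\lfloor\Sigma$ for a rectifiable set $\Sigma$. Then a subsequence converges to a flow that is almost regular for $t>0$ and has genus $\leq g$. The convergence is smooth near its regular points.
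\end{Theorem}

\begin{Corollary}\label{Cor_exist}
Every smooth, properly embedded surface $\Sigma\subset\IR^3$ of finite genus is the initial condition of an almost regular flow over $[0,\infty)$ of genus $\leq\genus(\Sigma)$.
\end{Corollary}

In higher dimensions the scalar curvature $R=|\bH|^2-|A|^2$ of the time-slices takes the place of the genus. We write $d\mu=d\mu_t\,dt$, and we denote parabolic balls by $P(X,r)$.

\begin{Theorem}\label{Thm_n}
For all $n\geq2$ and $\la<\infty$ there is an $\eps(n,\la)>0$ with the following property. Let $\MM$ be a nearly smooth flow with area ratios $\leq\la$. If one of the following statements holds on some neighborhood $W$ of $X_*$, then all three hold on a smaller neighborhood.
\begin{enumerate}[label=(\alph*)]
\item\label{n_a} There is a $k_0$ such that for all $k\geq k_0$ and $P(X,r)\subset W$
\[ \mu\big(\{R<-kr^{-2}\}\cap P(X,r)\big)\leq\eps k^{-1}r^{n+2}. \]
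\item\label{n_b} Every blow-up limit at a point of $W$ is smooth, embedded and of multiplicity one away from a closed set of dimension $\leq n-1$.
\item\label{n_c} For every $p\in[2,3)$ there is a $C$ such that $\int_{P(X,r)}\rr^{-p}\,d\mu\leq Cr^{n+2-p}$ for all $P(X,r)\subset W$.
\end{enumerate}
\end{Theorem}

If $n\geq3$, then by Chebyshev's inequality Statement~\ref{n_a} holds as soon as the negative part of $R$ is bounded in $L^{n/2}(\MM_t)$, uniformly in $t$. So Theorem~\ref{Thm_n} contains the multiplicity one theorem of \cite{HW} and extends it to all blow-up limits and to local, singular flows.

We do not prove the conjecture unconditionally for $n\geq3$: whether Statement~\ref{n_a} holds for all smooth flows of closed embedded hypersurfaces is left open. We also do not decide whether the set $Z$ in Theorem~\ref{Thm_Z} is empty for complete initial surfaces of bounded geometry and infinite genus. The constant $\kappa$ is probably not optimal.

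\subsection{Outline of the proof}
Following \cite{BK}, we merge the distance $\s$ to the nearest other sheet with the local scale and work with $\uu=\min\{\s,4\rr\}$. We do not integrate a differential inequality for $\uu$. Instead we bound $\sqrt\uu$ from below by barriers of the form
\[ \sqrt\sigma\,\big(1-(\text{a quadratic function})-G*\nu\big). \]
Here $G$ is the $n$-dimensional heat kernel, regarded as a function on $\IR^{n+1}\times\IR$, and $\nu$ is a measure on spacetime. These functions are subsolutions of the heat equation on every mean curvature flow. The quadratic term makes the argument local.

The main observation is that a subsolution cannot touch $\sqrt\uu$ at a point where the flow, viewed at scale $\uu$, has recently been close to a union of parallel hyperplanes. So there is a definite amount of curvature in the past of any contact point. If $\nu$ is a suitable curvature measure, then its potential pushes the barrier away from all such points. If $\nu$ also has small mass, then $\rr$ loses at most a fixed factor, outside a set of small measure, while the parabolic scale drops by a much larger factor.

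In dimension two the mass can be made small for the following reason. Where the flow is almost self-similar, a neck of size $r$ has persisted for a time $Nr^2$ with $N$ large. The potential of $|A|^2\mu$ at the neck is therefore at least $c\log N$. So we may divide this measure, whose mass is controlled by the genus, by $\log N$. This is a parabolic form of the fact that points in a surface have zero capacity, which also underlies \cite{CM12,LW}.

\subsection{Structure of the paper}
Section~\ref{sec_prelim} collects preliminaries. In Section~\ref{sec_contact} we study contact points. Section~\ref{sec_main} contains the comparison argument and the proof of Theorem~\ref{Thm_key}. In Section~\ref{sec_reg} we convert the resulting bounds into partial regularity. The remaining results are proved in Section~\ref{sec_proofs}.

\section{Preliminaries}\label{sec_prelim}
\subsection{Terminology and basic facts}
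For points $X=(x,t)$ and $X'=(x',t')$ we set $d(X,X')=\max\{|x-x'|,|t-t'|^{1/2}\}$. The open balls of this metric are the parabolic balls $P(X,r)$. We abbreviate $B_r=B(0,r)$. Unless we say otherwise, $C$ and $c$ are positive constants that depend only on $n$ and on a bound $\la$ for the area ratios.

For a linear hyperplane $S\subset\IR^{n+1}$ and a function $f$ on spacetime, let
\[ \square_Sf=\partial_tf-\tr_S\nabla^2f. \]
On $\MM_{\reg}$, with $S$ the tangent space, this is the intrinsic heat operator $\square$ applied to the restriction of $f$. We call a smooth $f$ a \textbf{strict subsolution} if $\square_Sf<0$ for all $S$. Set $G(x,t)=(4\pi t)^{-n/2}e^{-|x|^2/4t}$ for $t>0$ and $G=0$ otherwise. Then
\begin{equation}\label{eq_G}
\square_S\big(|x|^2+2nt\big)=0,\qquad\square_SG=\frac{|S^\perp x|^2}{4t^2}\,G\geq0\quad\text{for }t>0.
\end{equation}

Given $X_0=(x_0,t_0)$ and $b>0$, let
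\[ \Phi_{X_0}=\bH+\frac{(x-x_0)^\perp}{2(t_0-t)},\qquad\varphi=\Big(1-\frac{|x-x_0|^2-2n(t_0-t)}{b^2}\Big)_+^3. \]
As long as $\varphi$ is supported in $U$, the localized monotonicity formula \cite[Chapter~4]{Eck} states, in the integrated sense, that
\begin{equation}\label{eq_mono}
\frac d{dt}\int\varphi\,G(X_0-\cdot)\,d\mu_t\leq-\int|\Phi_{X_0}|^2\varphi\,G(X_0-\cdot)\,d\mu_t.
\end{equation}
For $t_0\leq T$ the limit of the integral on the left as $t\nearrow t_0$ is the Gaussian density $\Theta(X_0)$. It is upper semi-continuous under convergence of points and flows, and it is $\geq1$ on $\MM$. A flow is \textbf{unit-regular} if all points of density $1$ in $U\times I$ are regular.

By \eqref{eq_mono}, every point $X_*$ as in Subsection~\ref{subsec_results} has a neighborhood on which the area ratios are bounded. Choosing $b^2=2n\tau$ gives
\begin{equation}\label{eq_clear}
\int_{B(x,2\sqrt{n\tau})}G(x-y,\tau)\,d\mu_{t-\tau}(y)\geq\tfrac18\qquad\text{for all }(x,t)\in\MM,
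\end{equation}
provided that the ball lies in $U$ and $t-\tau\in I$. In particular, each point of $\MM$ is a limit of points of $\MM$ at earlier times. If $B(x,2r)\subset U$, then Brakke's inequality gives
\begin{equation}\label{eq_H}
\int_{P(X,r)}|\bH|^2\,d\mu\leq Cr^n.
\end{equation}
For a smooth surface of genus $\leq g$, Ilmanen's local Gauss--Bonnet estimate \cite[Theorem~3]{Ilm95} bounds $\int_{B(x,r)}|A|^2$ by $C\big(1+g+\int_{B(x,2r)}|\bH|^2\big)$. So for a flow as in Theorem~\ref{Thm_key} and $B(x,4r)\subset U$ we have
\begin{equation}\label{eq_A}
\int_{P(X,r)}|A|^2\,d\mu\leq C(1+g)r^2.
\end{equation}

The following maximum principle is well known \cite{AS,HeW}. We include the short proof.

\begin{Lemma}\label{Lem_max}
Let $f$ be smooth near $Y=(y,t_0)\in\MM$, and suppose that its restriction to $\MM\cap\{t\leq t_0\}$ has a local maximum at $Y$. Then $\square_Sf(Y)\geq0$ for some hyperplane $S$ orthogonal to $\nabla f(Y)$.
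\end{Lemma}

\begin{proof}
We may assume that the maximum is strict and that $f(Y)=0$. If the assertion fails, then $e^{\beta f}$ is a strict subsolution near $Y$ for large $\beta$. For small $\eta>0$ the function $\psi=(e^{\beta f}-1+\eta)^3_+$ vanishes on $\MM$ near the parabolic boundary of a small backward cylinder at $Y$, and $\square_S\psi\leq0$ for all $S$. Brakke's inequality gives $\int\psi\,d\mu_t=0$ in this cylinder. This contradicts \eqref{eq_clear}.
\end{proof}

\subsection{The local scale}
We use a variant of the local scale $r_{\loc}$ of \cite[Definition~2.4]{BK}. Let $\bN$ denote a unit normal.

\begin{Definition}\label{Def_r}
For $X=(x,t)\in U\times I$ let $\rr(X)\geq0$ be the supremum of all $r>0$ with the following properties: $B(x,5r)\subset U$, $t-r^2\geq a$, the ball $P(X,r)$ contains no singular point, and
\[ |(z-y)\cdot\bN(y,t')|\leq\frac{|z-y|^2}{10r}\qquad\text{for all }(y,t'),(z,t')\in\MM\cap P(X,r). \]
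\end{Definition}

These properties pass to smaller balls, so $\rr$ is $1$-Lipschitz with respect to $d$. It vanishes exactly on $\MM_{\sing}$. Within $P(X,\rr(X))$ each time-slice is a single graph of small slope, and $|A|\leq\sqrt n/\rr(X)$.

The next lemma summarizes the compactness and local regularity theorems for unit-regular flows \cite{Bra,Ilm94,Whi05,SW}.

\begin{Lemma}\label{Lem_conv}
Let $\MM^i$ be unit-regular flows with locally uniformly bounded area ratios, whose domains converge to $U\times(a,T)$. Then a subsequence converges to a unit-regular flow $\MM$, with $\mu^i_t\to\mu_t$ for all $t$. The convergence is smooth near $\MM_{\reg}$. If points $X_i$ in the domain of $\MM^i$ converge to $X=(x,t)\in U\times(a,T]$, then:
\begin{enumerate}[label=(\alph*)]
\item\label{conv_a} If $\Theta(X)<1+\eps_0(n)$, then $\Theta(X)\leq1$ and $\liminf\rr(X_i)>0$.
\item\label{conv_b} If $t<T$, then $\rr(X)\geq\limsup\rr(X_i)$.
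\end{enumerate}
\end{Lemma}

Suppose that $\MM$ is nearly smooth. Then any compact part of $\MM_{\sing}$ is covered by finitely many balls $P(X_j,r_j)$ with $\sum r_j^n$ arbitrarily small. This has two consequences. First, $\HH^{n-2}(\MM_{\sing,t})=0$ for almost all $t$. Second, for every compact $U'\subset U$,
\begin{equation}\label{eq_init}
\mu_t\big(\{\rr<\sigma\}\cap U'\big)\xrightarrow[\sigma\to0]{}0\qquad\text{locally uniformly in }t\in I.
\end{equation}

A unit-regular flow of surfaces in $\IR^3$ is \textbf{almost regular} \cite[Definition~2.6]{BK} if almost every time-slice consists of regular points, the genus of these slices is essentially bounded, and $r_{\loc}^{-2}$ is locally $\mu$-integrable. On compact subsets of $\IR^3\times I$ we have $r_{\loc}\geq c\min\{\rr,1\}$, with $c$ depending on the subset. So it is enough to check the last condition for $\rr$.

\begin{Lemma}\label{Lem_ar}
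Almost regular flows are nearly smooth.
\end{Lemma}

\begin{proof}
If $X$ is singular, then $r_{\loc}\leq Cr$ on $P(X,r)$, and $\mu(P(X,r))\geq cr^4$ for small $r$ by \eqref{eq_clear}. So the Radon measure $r_{\loc}^{-2}\mu$ gives mass $\geq cr^2$ to $P(X,r)$. It gives no mass to $\MM_{\sing}$. The lemma follows from Vitali's covering lemma.
\end{proof}

\subsection{Hypersurfaces with small total curvature}
The first half of the following proof is a standard argument for curvature varifolds \cite{Hut}. The second half uses embeddedness.

\begin{Lemma}\label{Lem_flat}
Let $\Sigma_i\subset B_{b_i}$, $b_i\to\infty$, be smooth, embedded hypersurfaces with area ratios $\leq\la$ and $\HH^{n-1}\big((\ov\Sigma_i\setminus\Sigma_i)\cap B_{b_i}\big)=0$. Suppose that $\int_{\Sigma_i\cap B_b}|A|\to0$ for every $b$. Then a subsequence converges, as varifolds, to a finite (possibly empty) sum of parallel hyperplanes with integer multiplicities.
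\end{Lemma}

\begin{proof}
By the area bounds and a cutoff argument, we may integrate by parts on $\Sigma_i$ as if it were properly embedded. Let $\varphi\in C^1_c(\IR^{n+1})$, let $\psi$ be a $C^1$-function on the Grassmannian, and let $S=T_x\Sigma_i$. The divergence theorem, applied to the tangential fields $\varphi\,\psi(S)\,Se$ for constant vectors $e$, gives
\[ \Big|\int_{\Sigma_i}\psi(S)\,S\nabla\varphi\Big|\leq C(\psi)\int_{\Sigma_i}|\varphi|\,|A|\longrightarrow0. \]
By Allard's theorem \cite{All}, a subsequence converges to an integral varifold $V$. The display shows that the restriction of $V$ to any Borel set of tangent directions is stationary. By monotonicity, each non-zero restriction of this kind has at least the area growth of a hyperplane. So only finitely many directions occur. The part of $V$ with direction $S$ is invariant under translations along $S$. Hence $V$ is a finite sum of hyperplanes.

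Suppose that two of them, $\Pi_1$ and $\Pi_2$, are not parallel. We may assume that $0\in\Gamma:=\Pi_1\cap\Pi_2$. Fix a small $\eta>0$ and $j\in\{1,2\}$, and let $\pi$ be the orthogonal projection onto $\Pi_j$. Choose $\varphi\geq0$ supported within distance $\eta$ of $\Pi_j$ with $\varphi=1$ on $\Pi_j\cap B_2$. Choose $\psi\geq0$ supported on directions $\eta$-close to $\Pi_j$ with $\psi(\Pi_j)=1$. Define on $\Pi_j$
\[ f_i(y)=\sum_{x\in\Sigma_i\cap\pi^{-1}(y)}\varphi(x)\,\psi(T_x\Sigma_i). \]
Orient $\Sigma_i$ by $\pi$ near the support of $\varphi\psi$. Stokes' theorem bounds the total variation of $f_i$ by $C\int_{\Sigma_i}|\nabla(\varphi\psi)|$, which is bounded in $i$. So $f_i$ converges in $L^1$, and by varifold convergence the limit is $\geq1$ on $\Pi_j\cap B_2$.

It follows that for all $w\in\Gamma\cap B_1$ outside a set of measure $o(1)$, and for $j=1,2$, the $2$-plane $w+\Gamma^\perp$ contains a point $x_j\in\Sigma_i$ such that $|x_j-w|\leq2\eta$ and $T_{x_j}\Sigma_i$ is $\eta$-close to $\Pi_j$. For large $i$, Sard's theorem and the coarea formula let us choose $w$ such that, in addition, this $2$-plane misses $(\ov\Sigma_i\setminus\Sigma_i)\cap B_3$ and meets $\Sigma_i\cap B_3$ transversally in curves over which $\int|A|\leq\eta$. Along the curve through $x_j$, the tangent space of $\Sigma_i$ then stays $C\eta$-close to $\Pi_j$. So the curves through $x_1$ and $x_2$ are disjoint, and they traverse the unit disk around $w$ close to two different diameters. This is impossible for small $\eta$.
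\end{proof}

\section{Contact points of the separation function}\label{sec_contact}
In this section $\MM$ is a nearly smooth flow with area ratios $\leq\la$.

\begin{Definition}
The \textbf{separation} at a regular point $X=(x,t)$ is
\[ \s(X)=\inf\big\{|y-x|\;:\;y\in\MM_t\setminus\{x\},\ |(y-x)\cdot\bN(X)|\geq\tfrac12|y-x|\big\}. \]
We set $\uu=\min\{\s,4\rr\}$ on $\MM_{\reg}$ and $\uu=0$ on $\MM_{\sing}$.
\end{Definition}

Definition~\ref{Def_r} implies $\s\geq\rr$, so $\rr\leq\uu\leq4\rr$. Since $\MM$ is closed and $\rr$ is continuous, $\uu$ is lower semi-continuous.

The next lemma is the two-point computation of \cite[Proposition~3.3]{BK}, which is stated there for the logarithm of the separation. At the angles allowed here it also works for the square root.

\begin{Lemma}\label{Lem_two}
Let $X_0=(x_0,t_0)$ be regular. Let $v>0$ be smooth near $X_0$, with $v^2\leq\s$ at all nearby points of $\MM\cap\{t<t_0\}$. Suppose that there is a $y_0\in\MM_{t_0}$ with
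\[ |y_0-x_0|\leq v^2(X_0),\qquad|(y_0-x_0)\cdot\bN(X_0)|>\tfrac12|y_0-x_0|. \]
Then $\square v(X_0)\geq0$.
\end{Lemma}

\begin{proof}
Set $w=v^2$ and $Y_0=(y_0,t_0)$. For $(x,t),(y,t)\in\MM$ close to $X_0$ and $Y_0$, respectively, we have
\begin{equation}\label{eq_two}
|y-x|\geq w(x,t)
\end{equation}
if $t<t_0$. By \eqref{eq_clear} and continuity this also holds if $t=t_0$. So there is equality at $(X_0,Y_0)$. After rescaling, $e=y_0-x_0$ is a unit vector and $w(X_0)=1$.

Let $S=T_{x_0}\MM_{t_0}$ and $\cos\alpha=|e\cdot\bN(X_0)|>\frac12$. By \eqref{eq_two} the intrinsic gradient of $w$ at $X_0$ is $-Se$, which has length $\sin\alpha$. Let $\pi:S\to e^\perp$ be the orthogonal projection, and let $O:S\to e^\perp$ be the rotation by $\alpha$ that fixes $S\cap e^\perp$. The Hilbert--Schmidt norm of $O-\pi$ is $1-\cos\alpha$.

Parameterize $\MM$ near $X_0$ by $\mathbf x(p,t)$, with $\partial_t\mathbf x=\bH$ and $\mathbf x(p_0,t_0)=x_0$. Choose a smooth unit vector field $E(p)$ with $E(p_0)=e$ and $dE_{p_0}=O-\pi$, and put $F=\mathbf x+wE$. At $(p_0,t_0)$ we have $dF=O$. So the identity
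\[ \zeta\big(F(p,t)-zE(p),t\big)=z \]
defines a smooth function $\zeta$ near $Y_0$ with $\nabla\zeta(Y_0)=-e$. By \eqref{eq_two}, $\zeta\leq0=\zeta(Y_0)$ on $\MM\cap\{t\leq t_0\}$. We apply Lemma~\ref{Lem_max} and differentiate $\zeta(F(p,t),t)=0$. Since $dF$ is an isometry onto $e^\perp$, we obtain
\[ 0\leq\square_{e^\perp}\zeta=e\cdot\square F=\square w+|dE|^2=2\square v-\tfrac12\sin^2\alpha+(1-\cos\alpha)^2. \]
The last two terms add up to $\frac12(1-\cos\alpha)(1-3\cos\alpha)\leq0$.
\end{proof}

\begin{Definition}
Let $X=(x,t)\in\MM$ with $r:=\uu(X)>0$. We call $X$ a \textbf{$K$-contact point} if $Q=B(x,Kr)\times[t-3r^2,t]$ lies in $U\times I$ and there is a strict subsolution $v$ near $Q$ such that $v(X)\geq\sqrt{\uu(X)}$, while $v<\sqrt\uu$ at all points of $\MM\cap Q$ before time $t$.
\end{Definition}

This notion is invariant under parabolic rescaling. The following is the main result of this section. Note that its constant does not depend on $\tau$.

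\begin{Proposition}\label{Prop_contact}
There is a $K(n,\la)\geq1$ such that the following holds. If $(0,0)$ is a $K$-contact point with $\uu(0,0)=1$, then for almost all $\tau\geq2$ with $-\tau\in I$
\begin{equation}\label{eq_contact}
\int_{B_K}|A|\,d\mu_{-\tau}+\int_{-\tau}^{-1}\int_{B_K}|\bH|\,d\mu_t\,dt\geq\frac1K.
\end{equation}
\end{Proposition}

\begin{proof}
We prove \eqref{eq_contact} whenever $\HH^{n-1}(\MM_{\sing,-\tau})=0$. Consider counterexamples $\MM^i$, $v_i$, $\tau_i$ with $K_i\to\infty$. After passing to a subsequence, the flows converge for $t>-3$ to a flow $(\mu_t)$ in $\IR^{n+1}$.

\medskip
\textit{Step 1: The limit consists of parallel hyperplanes.}
By Lemma~\ref{Lem_flat} we may assume that $\mu^i_{-\tau_i}$ converges to a measure supported on finitely many parallel hyperplanes. For non-negative $\varphi\in C^1_c(\IR^{n+1})$ and $t\in(-2,-1)$, Brakke's inequality gives
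\[ \int\varphi\,d\mu^i_t\leq\int\varphi\,d\mu^i_{-\tau_i}+K_i^{-1}\sup|\nabla\varphi|. \]
So $\mu_t$ is supported on the same hyperplanes. By the constancy theorem, its multiplicity on each of them is constant for almost all $t$, and it is non-increasing in time. Hence on some open interval $J\subset(-2,-1)$ we have $\mu_t=\sum_jm_j\HH^n\lfloor\Pi_j$, with parallel hyperplanes $\Pi_j$ and fixed integers $m_j\geq1$.

Fix $t_1\in J$. By the avoidance principle, the limit flow stays in $\bigcup_j\Pi_j$ after time $t_1$. Limits of points of $\MM^i$ have density $\geq1$. So on bounded subsets of $\{t\geq t_1\}$, the flow $\MM^i$ lies within distance $o(1)$ of $\bigcup_j\Pi_j$, up to its final time. In particular one hyperplane, say $\Pi_0$, contains the origin. Let $\delta\in(0,\infty]$ be its distance to the others. Let $\NN^i$ be the part of $\MM^i\cap\{t\geq t_1\}$ near $\Pi_0$. On any bounded set it is relatively open and closed for large $i$.

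\medskip
\textit{Step 2: $m_0=1$ and $\delta\geq1$.}
Set $\beta=0$ if $m_0\geq2$, and $\beta=\delta$ if $m_0=1$. We show that $\beta\geq1$, so assume that $\beta<\infty$. Then $\uu\leq\beta+o(1)$ on bounded subsets of $\NN^i_{t_1}$. Indeed, if $m_0\geq2$, then $\rr\to0$ there by Lemma~\ref{Lem_conv}\ref{conv_b}. If $m_0=1$, then $\NN^i_{t_1}$ converges smoothly, and every point of the other hyperplanes is a limit of points of $\MM^i_{t_1}$. So $\s\leq\delta+o(1)$.

Let $b\geq2$. Since $\rr(0,0)\leq1$ and $\rr$ is $1$-Lipschitz, we have $v_i<\sqrt\uu\leq3\sqrt b$ on $\MM^i\cap(\ov B_b\times[t_1,0))$. For any $\eta>0$ and large $i$, the strict subsolution
\[ v_i-\sqrt\beta-\eta-3b^{-3/2}\big(|x|^2+2n(t+3)\big) \]
is therefore negative on the parabolic boundary of $\NN^i\cap(\ov B_b\times[t_1,0))$. By Lemma~\ref{Lem_max} it is negative on this entire set. Passing to the origin gives
\[ 1\leq v_i(0,0)\leq\sqrt\beta+\eta+18nb^{-3/2}. \]
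Now let $\eta\to0$ and $b\to\infty$.

\medskip
\textit{Step 3: Conclusion.}
As $m_0=1$, the limit has density $\leq1$ along $\Pi_0$ at all times $\geq t_1$. By Lemma~\ref{Lem_conv}\ref{conv_a} and interior estimates, on bounded sets the time-slices of $\NN^i$ are single graphs that converge smoothly to $\Pi_0$. Since $\delta\geq1$, this gives $\rr(0,0)\geq\frac12$ for large $i$. So $\s(0,0)=\uu(0,0)=1$.

Let $y_i\in\MM^i_0$ be a point with $|y_i|=1$ that realizes $\s(0,0)$. It cannot lie on the almost flat graph $\NN^i_0$. So it approaches another hyperplane $\Pi_j$, and $\delta\geq1$ forces $|y_i\cdot\bN(0,0)|\to1$. Lemma~\ref{Lem_two} now gives $\square v_i(0,0)\geq0$, which is a contradiction.
\end{proof}

\section{The main argument}\label{sec_main}
Fix $K$ from Proposition~\ref{Prop_contact} and set
\[ L=4n,\qquad\sigma_0=\frac1{10K},\qquad\theta_0=\frac1{288n}. \]
Throughout this section $\MM$ is a nearly smooth flow with area ratios $\leq\la$, and
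\begin{equation}\label{eq_setup}
B_{10L}\subset U,\qquad-1\in I,\qquad T\geq0.
\end{equation}
For $0<r\leq1$ let $\qq(r)$ be the largest $\sigma\in(0,\sigma_0]$ such that
\[ \mu_{-r^2}\big(\{\rr<6n\sigma r\}\cap B_{2Lr}\big)\leq\tfrac18r^n. \]
It exists by \eqref{eq_init}. Our aim is a lower bound on $\qq(r)$ that does not depend on $r$.

We fix $\theta\in[\theta_0^2,\theta_0]$; no constant below depends on this choice. Every $r\leq\theta_0$ is a power of such a $\theta$, so it suffices to bound $\qq(\theta^j)$.

\subsection{A comparison principle}
For $\sigma\leq\sigma_0$ let $\ZZ_\sigma$ be the set of $K$-contact points in $\ov B_L\times[-1+4\sigma^2,-\theta^2]$ at which $\uu\leq\sigma$.

\begin{Definition}
A finite measure $\nu$ on spacetime \textbf{shields} $\ZZ_\sigma$ if for each $X=(x,t)\in\ZZ_\sigma$, with $r=\uu(X)$, one of the following holds:
\begin{align}
\int_{\{t'\leq t-r^2\}}G(X-X')\,d\nu(X')&\geq1,\label{eq_sh1}\\
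\int_{\{t-3r^2\leq t'\leq t-r^2\}}G(X-X')\,d\nu(X')&\geq10n\sqrt{r/\sigma}.\label{eq_sh2}
\end{align}
\end{Definition}

\begin{Proposition}\label{Prop_comp}
There is an $\eps_1(n,\la)>0$ such that the following holds. If $\sigma\leq\qq(1)$ and $\ZZ_\sigma$ is shielded by a measure of total mass $\|\nu\|\leq\eps_1$, then $\qq(\theta)\geq\min\{3\sigma,\sigma_0\}$.
\end{Proposition}

\begin{proof}
Cover the singular points in $\ov B_L\times[-1,-\theta^2]$ by finitely many balls $P(X_j,r_j)$, where $X_j=(x_j,t_j)$. Let $\nu_0$ be the sum of point masses of weight $C(n)r_j^n$ at the points $(x_j,t_j-2r_j^2)$. Here $C(n)$ is chosen so that the potential of the $j$-th mass is $\geq1$ on $P(X_j,r_j)$. As $\MM$ is nearly smooth, we can arrange that $\|\nu_0\|\leq\eps_1$.

Choose $\eta>0$, smaller than all $r_j$, such that $\uu\geq\eta$ on the uncovered part of $\MM\cap(\ov B_L\times[-1,-\theta^2])$. Let $G_\eta=\chi(t/\eta^2)G$, where $\chi$ is smooth and non-decreasing with $\chi=0$ on $(-\infty,\frac12]$ and $\chi=1$ on $[1,\infty)$. Set $Y=\{y\in B_{2L}:\rr(y,-1)<6n\sigma\}$, so that $\mu_{-1}(Y)\leq\frac18$. For $t>-1$ define
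\begin{align*}
h(x,t)&=8\int_YG(x-y,t+1)\,d\mu_{-1}(y),\\
v&=\sqrt\sigma\Big(1-\frac{|x|^2+(2n+1)(t+1)}{L^2}-h-G_\eta*(\nu+\nu_0)\Big).
\end{align*}
By \eqref{eq_G}, $v$ is a strict subsolution.

\begin{Claim}
We have $v<\sqrt\uu$ on $\MM\cap\{-1+\sigma^2\leq t\leq-\theta^2\}$.
\end{Claim}

\begin{proof}
The inequality is clear where $|x|\geq L$, where $\uu\geq\sigma$, and on the balls $P(X_j,r_j)$.

It also holds at times $t=-1+\tau$ with $\sigma^2\leq\tau\leq4\sigma^2$. Indeed, suppose that $|x|<L$ and $\uu(x,t)<\sigma$. Then $\rr(\cdot,-1)<\sigma+4\sqrt n\,\sigma$ on $B(x,2\sqrt{n\tau})$, so this ball lies in $Y$. By \eqref{eq_clear} we have $h(x,t)\geq1$, and hence $v(x,t)<0$.

Suppose that the claim fails. By lower semi-continuity it fails at an earliest point $X=(x,t)$. By the preceding remarks, $X\in\ZZ_\sigma$ and $r:=\uu(X)\geq\eta$. So we may replace $G$ by $G_\eta$ in \eqref{eq_sh1} and \eqref{eq_sh2}. The bound \eqref{eq_sh1} would give $v(X)<0$. Hence \eqref{eq_sh2} holds.

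Let $\nu'$ be the restriction of $\nu$ to the times in $[t-3r^2,t-r^2]$, and set $v'=v+\sqrt\sigma\,G_\eta*\nu'$. Then
\begin{equation}\label{eq_vprime}
v'(X)\geq(1+10n)\sqrt r.
\end{equation}
The function $v'$ has the same form as $v$, with $\nu-\nu'$ in place of $\nu$. So it is a strict subsolution, and it is negative outside $B_L$. At time $t-3r^2$ it agrees with $v$. For $y\in\MM_{t-3r^2}$ the Lipschitz bound on $\rr$ therefore gives
\[ v'(y,t-3r^2)<2\sqrt{3r+|y-x|}\leq\sqrt r\,\big(4+r^{-2}|y-x|^2\big). \]
By Lemma~\ref{Lem_max} and \eqref{eq_G}, we conclude that for $(y,t')\in\MM$ with $t-3r^2\leq t'\leq t$
\[ v'(y,t')\leq\sqrt r\,\Big(4+\frac{|y-x|^2+2n(t'-t+3r^2)}{r^2}\Big). \]
At $X$ this reads $v'(X)\leq(4+6n)\sqrt r$, which contradicts \eqref{eq_vprime}.
\end{proof}

On $B_1\times\{-\theta^2\}$ the quadratic term in $v$ is at most $\frac18$, and $h\leq\mu_{-1}(Y)\leq\frac18$. So at points of $\MM$ in this set where $G_\eta*(\nu+\nu_0)\leq\frac14$, the claim gives $\uu>\sigma/4$ and thus $\rr>\sigma/16$. By the area bounds, any translate of $G$ has integral $\leq C$ over $B_1$ with respect to $\mu_{-\theta^2}$. Chebyshev's inequality yields
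\[ \mu_{-\theta^2}\big(\{\rr<\tfrac\sigma{16}\}\cap B_1\big)\leq C\|\nu+\nu_0\|\leq2C\eps_1\leq\tfrac18\theta^n \]
for a suitable $\eps_1$. Since $18n\theta\leq\frac1{16}$ and $2L\theta\leq1$, this proves the proposition.
\end{proof}

\subsection{Two shielding measures}
Set $\Omega=B_{2L}\times([-2,-\theta^2]\cap I)$ and $\Phi=\Phi_{(0,0)}$. Note that $|\Phi-\bH|\leq C$ on $\Omega$.

\begin{Lemma}\label{Lem_shield}
There are constants $c_1,C_1>0$, depending only on $n$ and $\la$, such that for $\sigma\leq\sigma_0$:
\begin{enumerate}[label=(\alph*)]
\item\label{sh_a} The measure $\nu_\sigma=C_1\sigma^{-1/2}|A|^{3/2}\,\mu\lfloor(\Omega\cap\{|A|\geq c_1/\sigma\})$ shields $\ZZ_\sigma$.
\item\label{sh_b} Suppose that $n=2$, $-2\in I$, $N\geq4$ and $\sigma\leq c_1/N$. Then the measure
\[ C_1\Big(\frac{|A|^2}{\log N}+N^2|\Phi|^2\Big)\mu\lfloor\Omega \]
shields $\ZZ_\sigma$.
\end{enumerate}
\end{Lemma}

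\begin{proof}
Let $X=(x,t)\in\ZZ_\sigma$ and $r=\uu(X)\leq\sigma$.

\ref{sh_a} The set $Q=B(x,Kr)\times[t-3r^2,t-r^2]$ lies in $\Omega$. Integrating \eqref{eq_contact} over $\tau\in[2,3]$ and using $|\bH|\leq\sqrt n|A|$ gives $\int_Q|A|\,d\mu\geq cr^{n+1}$. If $c_1$ is small, then the points with $|A|<c_1/r$ contribute at most $\frac c2r^{n+1}$. At the remaining points $|A|\geq c_1/\sigma$ and $|A|^{3/2}\geq(c_1/r)^{1/2}|A|$. Since $G(X-\cdot)\geq cr^{-n}$ on $Q$, we obtain
\[ \int_QG(X-\cdot)\,d\nu_\sigma\geq c\,C_1\sqrt{c_1r/\sigma}. \]
This gives \eqref{eq_sh2} if $C_1$ is large.

\ref{sh_b} The set $B(x,Kr)\times[t-Nr^2,t-r^2]$ lies in $\Omega$. The potentials of $|A|^2\mu$ and $|\Phi|^2\mu$ are scale-invariant, so we may translate and rescale such that $X=(0,0)$ and $r=1$. The rescaled field $\Phi$ satisfies $|\Phi-\bH|\leq C\sigma$. On $B_K\times\{-\tau\}$ with $\tau\geq1$ we have $G(X-\cdot)\geq c/\tau$. Let $Q=B_K\times[-N,-1]$.

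Suppose first that $\int_Q|\bH|\,d\mu\leq\frac1{2K}$. Then \eqref{eq_contact} and the Cauchy--Schwarz inequality give $\int_{B_K}|A|^2\,d\mu_{-\tau}\geq c$ for almost all $\tau\in[2,N]$. Hence
\[ \int_QG(X-\cdot)|A|^2\,d\mu\geq c\int_2^N\frac{d\tau}\tau\geq\frac c2\log N. \]
Otherwise $\int_Q|\Phi|\,d\mu\geq\frac1{2K}-C\sigma N\geq\frac1{4K}$, provided that $c_1$ is small. As $\mu(Q)\leq CN$, this gives $\int_Q|\Phi|^2d\mu\geq c/N$, and therefore $\int_QG(X-\cdot)|\Phi|^2\,d\mu\geq c/N^2$. In both cases \eqref{eq_sh1} holds if $C_1$ is large.
\end{proof}

To make the mass of $\nu_\sigma$ small we average over $\sigma$. For a function $f\geq0$ let
\[ m_f(\sigma)=C_1\sigma^{-1/2}\int_{\Omega\cap\{f\geq c_1/\sigma\}}f^{3/2}\,d\mu. \]
By Fubini's theorem, $\int_0^\infty m_f(\sigma)\,\frac{d\sigma}\sigma=2C_1c_1^{-1/2}\int_\Omega f^2\,d\mu$. So if $f\in L^2(\Omega,\mu)$, then for every $\sigma_1>0$ there is a $\sigma$ with
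\begin{equation}\label{eq_pigeon}
\tfrac13\exp\Big({-C\int_\Omega f^2\,d\mu}\Big)\sigma_1\leq\sigma\leq\sigma_1,\qquad m_f(\sigma)\leq\tfrac12\eps_1.
\end{equation}

\subsection{Proof of the key estimate}
We apply the preceding results to the rescaled flows $\theta^{-j}\MM$, $j\geq0$, which also satisfy \eqref{eq_setup}. Let $\qq_j=\qq(\theta^j)$. Let $E_j$ and $D_j$ be the integrals of $|A|^2$ and $|\Phi|^2$ over $\Omega$ for the $j$-th flow. We claim that
\begin{equation}\label{eq_sumD}
\sum_{j\geq0}D_j\leq C.
\end{equation}
Indeed, $D_0\leq C$ by \eqref{eq_H}. For $j\geq1$ the sets $B_{2L\theta^j}\times[-2\theta^{2j},-\theta^{2j+2}]$ lie after time $-1$ and overlap at most twice. On the $j$-th set, the weight in \eqref{eq_mono} with $b=4L$ is at least $c\theta^{-nj}$. So \eqref{eq_sumD} follows from \eqref{eq_mono}.

\begin{proof}[Proof of Theorem~\ref{Thm_key}]
We may assume that $(x_0,t_0)=(0,0)$. By \eqref{eq_A} we have $E_j\leq C(1+g)$. Apply \eqref{eq_pigeon} with $f=|A|$ and $\sigma_1=\qq_j$. Then Lemma~\ref{Lem_shield}\ref{sh_a} and Proposition~\ref{Prop_comp} give, for all $j$,
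\begin{equation}\label{eq_crude}
\qq_{j+1}\geq e^{-C(1+g)}\qq_j.
\end{equation}

Next choose $N=e^{C'(1+g)}$, with $C'=C'(\la)$ so large that $N\geq4$ and
\[ C_1\Big(\frac{E_j}{\log N}+\frac1N\Big)\leq\eps_1\qquad\text{for all }j. \]
If $j\geq1$ and $D_j\leq N^{-3}$, then Lemma~\ref{Lem_shield}\ref{sh_b} and Proposition~\ref{Prop_comp} give
\[ \qq_{j+1}\geq\min\{\qq_j,c_1/N\}. \]
By \eqref{eq_sumD} there are at most $CN^3$ other indices, and for these we use \eqref{eq_crude}. Hence
\[ \qq_j\geq e^{-C(1+g)N^3}\min\{\qq_0,c_1/N\}\qquad\text{for all }j. \]
The hypothesis says that $\qq_0\geq\min\{\sigma/12,\sigma_0\}$. As $2L=16$ and $\theta_0=\frac1{576}$, the theorem follows.
\end{proof}

The corresponding estimate in general dimension needs only the first shielding measure.

\begin{Proposition}\label{Prop_n}
There is an $\eps(n,\la)>0$ such that the following holds. Suppose that the bound in Theorem~\ref{Thm_n}\ref{n_a} holds for $X=(0,0)$, all $r\leq2L$ and all $k\geq k_0$. Then $\qq(r)\geq c(n,\la,k_0)\,\qq(1)$ for all $r\leq\theta_0$.
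\end{Proposition}

\begin{proof}
Consider the $j$-th flow, and let $\Omega'$ be the part of $\Omega$ where $|\bH|^2<\frac12|A|^2$. There we have $R<-\frac12|A|^2$. So for all $s$ that are large in terms of $k_0$,
\[ \mu(\Omega'\cap\{|A|\geq s\})\leq C\eps s^{-2},\qquad\text{and hence}\qquad\int_{\Omega'\cap\{|A|\geq s\}}|A|^{3/2}\,d\mu\leq C\eps s^{-1/2}. \]
On $\Omega\setminus\Omega'$ we have $|A|\leq\sqrt2|\Phi|+C$, so $|A|\leq2|\Phi|$ wherever $|A|$ is large. Thus there is a $\sigma_*(n,\la,k_0)>0$ such that
\[ \|\nu_\sigma\|\leq C\eps+m_{2|\Phi|}(\sigma)\qquad\text{for all }\sigma\leq\sigma_*. \]
Fix $\eps$ with $C\eps\leq\frac12\eps_1$. Then \eqref{eq_pigeon}, Lemma~\ref{Lem_shield}\ref{sh_a} and Proposition~\ref{Prop_comp} give
\[ \qq_{j+1}\geq e^{-CD_j}\min\{\qq_j,\sigma_*\}. \]
The proposition now follows from \eqref{eq_sumD}.
\end{proof}

\section{Partial regularity}\label{sec_reg}
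In this section $\FF$ is a family of pairs $(\MM,P)$. Here $\MM$ is a nearly smooth flow with area ratios $\leq\la$, and $P\subset U\times(a,\infty)$ is a parabolic ball. A \textbf{model} of $\FF$ is a Brakke limit of translated and rescaled members of $\FF$ for which the images of the balls $P$ exhaust spacetime. By a diagonal argument, tangent flows of models are models. This includes tangent flows at the final time.

A \textbf{book} is a flow that for $t<0$ is a static, non-zero sum of half-hyperplanes with a common boundary. It is \textbf{trivial} if this sum is a hyperplane of multiplicity one.

\begin{Definition}
Let $\Lambda\geq10n$. A pair $(\MM,P)$ is \textbf{$\Lambda$-controlled} if for all $X=(x,t)$ with $t\leq T$ and all $r$ with $P(X,\Lambda r)\subset P$ we have
\begin{equation}\label{eq_control}
\mu_{t-r^2}\big(\{\rr<r/\Lambda\}\cap B(x,8nr)\big)\leq\tfrac18r^n,\qquad\int_{P(X,r)}|A|^{3/2}\,d\mu\leq\Lambda r^{n+1/2}.
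\end{equation}
\end{Definition}

\begin{Lemma}\label{Lem_book}
If all members of $\FF$ are $\Lambda$-controlled, then no model is a non-trivial book.
\end{Lemma}

\begin{proof}
Suppose that rescaled members converge to a book. If one of its half-hyperplanes had multiplicity $\geq2$, then $\rr\to0$ along it by Lemma~\ref{Lem_conv}\ref{conv_b}. This would violate the first bound in \eqref{eq_control} for a small ball centered on it.

So the convergence is smooth away from the common boundary, and $|A|\to0$ there. By the second bound in \eqref{eq_control} and H\"older's inequality, $\int|A|\,d\mu\to0$ on compact subsets of $\{t<0\}$. After passing to a subsequence, Lemma~\ref{Lem_flat} applies at almost every negative time. Hence the book is trivial.
\end{proof}

The next lemma is an instance of dimension reduction \cite{Whi97}. Integral bounds of this kind for mean curvature flow go back to \cite{CHN}.

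\begin{Lemma}\label{Lem_reg}
Suppose that no model of $\FF$ is a non-trivial book, and let $2\leq p<3$. Then:
\begin{enumerate}[label=(\alph*)]
\item\label{reg_a} The singular set of every model has dimension $\leq n-1$. The same holds within $P$ for every Brakke limit of members of $\FF$ that have the same ball $P$.
\item\label{reg_b} There is a $C(\FF,p)$ such that $\int_{P(X,r)}\rr^{-p}\,d\mu\leq C(\FF,p)\,r^{n+2-p}$ whenever $(\MM,P)\in\FF$ and $P(X,2r)\subset P$.
\item\label{reg_c} For the limits in \ref{reg_a}, the function $\rr^{-p}$ is locally integrable.
\end{enumerate}
\end{Lemma}

\begin{proof}
Consider a non-zero model that for $t<0$ is a static cone $\IR^{n-2}\times\mathcal C$. Its tangent flows at points off $\IR^{n-2}\times\{0\}$ are books, hence trivial. So the link of $\mathcal C$ is a disjoint union of great circles in $S^2$ of multiplicity one. Thus the cone is a hyperplane of multiplicity one.

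Now take one of the limits in \ref{reg_a}, extended by zero after its final time. By White's stratification theorem \cite{Whi97}, every point of positive density outside a set of dimension $\leq n-1$ has a tangent flow that for $t<0$ is a static cone splitting off $\IR^{n-2}$. So the closed set $\{\Theta>1\}$, including its points at the final time, has dimension $\leq n-1$. This proves \ref{reg_a}.

Let $\beta=n+2-p>n-1$. We claim that there is a $\delta\in(0,\frac12)$ with the following property. If $(\MM,P)\in\FF$ and $P(X,r/\delta)\subset P$, then $\MM\cap P(X,r)\cap\{\rr\leq\delta r\}$ is covered by finitely many balls $P(X_j,r_j)$ with
\[ d(X_j,X)\leq r,\qquad\sum_jr_j^\beta\leq(r/2)^\beta. \]
Otherwise, take counterexamples with $\delta\to0$, normalized so that $X=(0,0)$ and $r=1$. A subsequence converges to a model. For this model, the compact set $\{\Theta>1\}\cap\ov{P(X,1)}$ has a cover of the required form. By Lemma~\ref{Lem_conv}\ref{conv_a}, the same cover eventually works along the sequence. This proves the claim.

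The new balls again satisfy $P(X_j,r_j/\delta)\subset P$, so we can iterate. The sum of the $\beta$-th powers of the radii of all generations is at most $2r^\beta$. Each regular point of $P(X,r)$ lies in one of these balls, of radius $r'$ say, and satisfies $\rr>\delta r'$. Such a ball has measure $\leq2\la(r')^{n+2}$. Hence
\[ \int_{P(X,r)}\rr^{-p}\,d\mu\leq4\la\delta^{-p}r^\beta. \]
Assertion \ref{reg_b} follows by covering a given ball of radius $r$ with balls of radius $\delta r$. Assertion \ref{reg_c} follows from \ref{reg_b}, Lemma~\ref{Lem_conv}\ref{conv_b} and Fatou's lemma, since the functions $\rr$ are uniformly Lipschitz.
\end{proof}

\section{Proofs of the main theorems}\label{sec_proofs}

\begin{proof}[Proof of Theorem~\ref{Thm_main}]
After restricting to a neighborhood of $X_*$, we may assume that the area ratios are $\leq\la$ and that the genus bound holds on all of $U\times I$. Choose $r_0$ with $P(X_*,20Lr_0)\subset U\times(a,\infty)$, and let $P=P(X_*,\frac12r_0)$.

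For $(x,t)\in P$ with $t\leq T$, the times $t-r_0^2$ lie in a compact subset of $I$. By \eqref{eq_init}, the flows $r_0^{-1}(\MM-(x,t))$ therefore satisfy the hypothesis of Theorem~\ref{Thm_key} at the origin with a uniform $\sigma>0$. That theorem gives the first bound in \eqref{eq_control} for some $\Lambda$. The second follows from \eqref{eq_A} and H\"older's inequality. So $(\MM,P)$ is $\Lambda$-controlled.

Every blow-up limit at $X_*$ is a model of the family $\{(\MM,P)\}$. By Lemmas~\ref{Lem_book} and \ref{Lem_reg}, its singular set has dimension $\leq1$ and $\rr^{-2}$ is locally integrable. So almost every time-slice consists of regular points. At such times the convergence is smooth, which shows that almost every time-slice has genus $\leq g$. The limit is unit-regular by Lemma~\ref{Lem_conv}, and hence almost regular. A tangent flow is self-similar for $t<0$, so all its negative time-slices are regular.
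\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_n}]
Let $\eps$ be the constant from Proposition~\ref{Prop_n}.

Assume \ref{n_a}. Choose $r_0$ and $P$ as in the previous proof, with $P(X_*,20Lr_0)\subset W$. The first bound in \eqref{eq_control} follows from \eqref{eq_init} and Proposition~\ref{Prop_n}. For the second, note that $|A|^2\leq|\bH|^2+\max\{-R,0\}$. The $\frac34$-th powers of these two terms have the required integral bounds, by \eqref{eq_H} and by \ref{n_a}, respectively. So $(\MM,P)$ is $\Lambda$-controlled for some $\Lambda$. Lemmas~\ref{Lem_book} and \ref{Lem_reg} give \ref{n_b} on $P$.

Assume \ref{n_b}, and let $P\subset U\times(a,\infty)$ be a ball around $X_*$ with $\ov P\subset W$. A model of $\{(\MM,P)\}$ that is defined for all $t<0$ is a blow-up limit at a point of $\ov P$. The singular set of a non-trivial book has dimension $\geq n+1$, so no such book is a model. Lemma~\ref{Lem_reg}\ref{reg_b} gives \ref{n_c} on a smaller ball.

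Assume \ref{n_c}. We have $R\geq-|A|^2\geq-n\rr^{-2}$. Chebyshev's inequality with $p=\frac52$ bounds the left-hand side in \ref{n_a} by a constant times $k^{-5/4}r^{n+2}$. This gives \ref{n_a} for large $k_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_Z}]
We use the uniqueness of cylindrical tangent flows: if one tangent flow at a point is a round shrinking cylinder of multiplicity one, then all tangent flows at this point coincide. This is due to Colding--Minicozzi \cite{CM15}; see \cite{HZ} for flows in an open set.

\begin{Claim}\label{Cl_f}
Let $f\in C_c^\infty(U)$ with $0\leq f\leq1$, and suppose that $\{0<f<1\}$ is disjoint from $Z$. Then there is a $\gamma\in(0,1)$ such that the compact surfaces $\MM_t\cap\{f\geq\gamma\}$ are mutually diffeomorphic for all $t$ close to $T$.
\end{Claim}

\begin{proof}
We divide the points $x\in U\setminus Z$ with $\Theta(x,T)>0$ into three sets.

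The points of density $1$ form a smooth surface $\Sigma_2$, near which the flow extends smoothly to time $T$. Let $\Sigma_0$ be the set of remaining points at which no tangent flow splits off a line. It has dimension $0$ by \cite{Whi97}. At a point $x$ of the rest, $\Sigma_1$, some tangent flow is the product of a line with a smooth, embedded, non-flat shrinking curve. By \cite{AL} it is a round cylinder, so it is unique. Let $\ell_x$ be its axis.

By upper semi-continuity of the density, points $y\in\Sigma_1$ near $x\in\Sigma_1$ have distance $o(|y-x|)$ from $x+\ell_x$. So $\Sigma_1$ is covered by countably many Lipschitz curves \cite[Lemma~15.13]{Mat}. Let $\Sigma_1'\subset\Sigma_1$ be the set where $df(\ell_x)=0$. For $x\in\Sigma_1'$ and $y\in\Sigma_1$ we have $f(y)-f(x)=o(|y-x|)$. Hence the derivative of $f$ along each of the curves vanishes almost everywhere on $\Sigma_1'$, and $f(\Sigma_1')$ is a null set. By Sard's theorem we can choose a regular value $\gamma\in(0,1)$ of $f|_{\Sigma_2}$ that does not lie in $f(\Sigma_0\cup\Sigma_1')$.

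It suffices to show that $\gamma$ is a regular value of $f|_{\MM_t}$ for all $t$ close to $T$. Otherwise there are critical points $y_i\in\MM_{t_i}\cap\{f=\gamma\}$ with $(y_i,t_i)\to(x,T)$. By the choice of $\gamma$ we have $x\in\Sigma_1\setminus\Sigma_1'$. Rescale around $(x,T)$ so that $(y_i,t_i)$ has parabolic distance $1$ from the origin. The flows converge to the shrinking cylinder with axis $\ell_x$. The points subconverge to a point $(y,t)\neq(0,0)$ of positive density with $df_x(y)=0$. As $df_x(\ell_x)\neq0$, we must have $t<0$. So the convergence is smooth near $(y,t)$. The tangent plane of the cylinder there contains $\ell_x$, so $y_i$ is not a critical point for large $i$. This is a contradiction.
\end{proof}

If the genus stays bounded near $x$, then Theorem~\ref{Thm_main} applies at all nearby points, so $x\notin Z$. Conversely, if $x\notin Z$, then apply the claim to a function $f$ supported in $U\setminus Z$ with $f(x)=1$. This proves (a).

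Suppose that $Z$ has a compact component. Since $Z$ is locally compact, this component lies in a compact, relatively open subset $Z'\subset Z$. Choose $f$ supported in $U\setminus(Z\setminus Z')$ with $f=1$ on $Z'$. By the claim, the genus stays bounded near $Z'$. This contradicts (a), and so proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_cpt}]
By \eqref{eq_mono} the area ratios are uniformly bounded on bounded subsets of spacetime. So a subsequence converges to a Brakke flow $(\mu_t)_{t\in[0,T)}$ with $\mu_0=\HH^2\lfloor\Sigma$, which is unit-regular for $t>0$.

Fix $b>0$. Let $Y_t$ be the set of singular points of the limit in $\ov B_b$ at time $t$, and let $Y_t'$ be its $3\sqrt t$-neighborhood. Let $x\in\Sigma$ be a point at which $\mu_0$ has a tangent plane of multiplicity one. By \eqref{eq_mono}, we have $\Theta(\cdot,t)<1+\eps_0$ on $B(x,3\sqrt t)$ for small $t$, so $x\notin Y_t'$. Almost every point of $\Sigma$ is of this kind. Hence $\mu_0(Y_t')\to0$ as $t\searrow0$.

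Brakke's inequality for the test function $(x',t')\mapsto(9t-|x'-y|^2-4t')_+^3$ gives $\mu_t(B(y,\sqrt t))\leq C\mu_0(B(y,3\sqrt t))$. Covering $Y_t$ by balls of bounded overlap, we find that $\mu_t(Y_t)\leq C\mu_0(Y_t')\to0$. Now use Lemma~\ref{Lem_conv}\ref{conv_a} and weak convergence. For any $\eta>0$ we obtain an arbitrarily small $t_1>0$ and a $\sigma>0$ such that
\[ \mu^i_{t_1}\big(\{\rr<\sigma\}\cap B_b\big)\leq\eta\qquad\text{for all large }i. \]

Let $X_*$ be a point with $0<t_*<T$. Choose $b$ large, $\eta$ small and $t_1<\frac12t_*$. Then for all $(x,t)$ near $X_*$ and all large $i$, Theorem~\ref{Thm_key} applies to $(t-t_1)^{-1/2}(\MM^i-(x,t))$, restricted to a bounded set, with uniform constants. Together with \eqref{eq_A}, this shows that the pairs $(\MM^i,P)$ are $\Lambda$-controlled for a fixed ball $P$ around $X_*$ and a fixed $\Lambda$. We conclude as in the proof of Theorem~\ref{Thm_main}.
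\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor_exist}]
Choose radii $b_i\to\infty$ such that $\partial B_{b_i}$ is transverse to $\Sigma$. The boundary circles of $\Sigma\cap\ov B_{b_i}$ bound pairwise disjoint disks outside $B_{b_i}$. Attaching these disks smoothly gives closed, embedded surfaces of genus $\leq\genus(\Sigma)$ that agree with $\Sigma$ in $B_{b_i}$.

By \cite[Corollary~1.4 and Section~7]{BK}, every closed, embedded surface has arbitrarily small smooth perturbations whose level set flows are almost regular, with genus bounded by the initial genus. Apply Theorem~\ref{Thm_cpt} to such flows, whose initial surfaces converge locally smoothly to $\Sigma$. By the local regularity theorem they satisfy uniform smooth bounds near each point of $\Sigma\times\{0\}$. So the limit attains the initial condition $\Sigma$ smoothly.
\end{proof}

\end{document}
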